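# Hydrodynamic limit and cutoff for the dynamical bead model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The dynamical bead model is a planar array of Brownian particles kept interlaced by mutual reflection. We prove that, in a domain of size $L$ with fixed boundary heights, its diffusively rescaled interface converges to the gradient flow of an explicit surface energy. The error is polynomially small in $L$, uniformly over all times and all initial configurations. No smoothness of the limiting profile is assumed, and the boundary data may be discontinuous. We also show that the mixing time is of order $L^2\log L$ and that there is a total variation cutoff with a window of order at most $L^2$. The results apply to planar boundary conditions, to Gelfand–Tsetlin polytopes and to continuous Young tableaux. A main ingredient is a dimension-free contraction estimate for the synchronous coupling, valid in every finite domain.

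*MSC subject classifications.* Primary 60K35, 60J60; secondary 82C24, 60J55.

*Keywords.* Reflected Brownian motion, bead model, synchronous coupling, hydrodynamic limit, surface tension, cutoff.

## 1. Introduction

The bead model of Boutillier [5] describes points on parallel lines, with the points on neighboring lines interlaced. It is the limit of random lozenge tilings in which one type of lozenge becomes rare. Cannizzaro, Giles and Toninelli [7] recently introduced a reversible dynamics for it, in which the beads perform Brownian motions and reflect off each other. Formally, this is the corresponding limit of the zero temperature Glauber dynamics of a three-dimensional Ising interface. They constructed the stationary process in infinite volume and computed its diffusivity matrix. According to the program of Spohn [23], such an interface should move, out of equilibrium, by a gradient flow of its surface energy. One also expects it to equilibrate in a time of order $L^2\log L$ in a domain of size $L$. We prove both statements for the dynamical bead model with fixed boundary heights.

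Hydrodynamic limits for gradient interfaces with smooth, uniformly convex potentials were proved on the torus in [12], with boundary conditions in [19], and with rates in [2]. The bead potential takes only the values $0$ and $\infty$, so these results do not apply. For hard constraints, the closest result is [16], which treats a modified lozenge dynamics with periodic boundary conditions as long as the limit equation has a smooth solution. For the Glauber dynamics of lozenge tilings, mixing times of order $L^2$ up to logarithmic factors were obtained in [9] for planar boundary conditions, and of order $L^{2+o(1)}$ in [17] for limit shapes without facets. Wilson [26] proved an upper bound of order $L^2\log L$ for a dynamics with nonlocal moves. Cutoff is known for one-dimensional convex interfaces [8] and for the lattice free field [13]. For nonnegatively curved diffusions, it follows from the divergence of the product of the spectral gap and the mixing time [21, 20]. To our knowledge, neither a hydrodynamic limit nor the order of the mixing time was known for the bead dynamics in any domain. Theorem 2 gives a quantitative hydrodynamic limit for arbitrary initial data and a general class of boundary data. Theorems 3 and 4 give the order of the mixing time and cutoff in the same generality. The regularity of the limit shape needed for this is proved rather than assumed.

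## 2. Model, notation and assumptions

Order $\mathbb Z^2$ and $\mathbb R^2$ coordinatewise, and put $\mathbf 1=(1,1)$. *Increasing* always means nondecreasing. An *edge* is a pair $(u,v)$ of sites with $v-u\in\{e_1,e_2\}$. A bead configuration is an increasing function $y:\mathbb Z^2\to\mathbb R$. The $k$-th bead on line $j$ has height $y_{je_1+k\mathbf 1}$, and monotonicity says that consecutive lines interlace.

Fix a set $V\subset\mathbb Z^2$ of $n$ sites and freeze the heights outside $V$. The configurations with these frozen heights form a convex polytope $\mathcal P\subset\mathbb R^V$, which we assume to have nonempty interior. The dynamical bead model is normally reflected Brownian motion in $\mathcal P$:
$$
Y_v(t;y)=y_v+B_v(t)+\sum_{e=(u,v)}\ell_e(t)-\sum_{e=(v,u)}\ell_e(t),\qquad v\in V. \tag{1}
$$
Here the $B_v$ are independent standard Brownian motions. Each $\ell_e$ is continuous and increasing, and grows only when the endpoints of $e$ have equal heights. Equation (1) determines a unique strong solution $Y$ [25], which is reversible for the uniform law $\pi$ on $\mathcal P$. We use the same $B$ for all initial conditions. This is the *synchronous coupling*.

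For the scaling limit, fix $D\subset\mathbb R^2$ and $g:\mathbb R^2\to\mathbb R$. Take $V=\{v:v/L\in D\}$, with frozen heights $g(v/L)$, and call the polytope $\mathcal P_L$.

**Assumptions.**

- (A1) $D$ is a bounded Lipschitz domain, and $g$ is bounded and increasing.
- (A2) There is $\kappa>0$ such that $g(x')-g(x)\ge\kappa|x'-x|_1$ whenever $x\le x'$, $|x'-x|_1\le1$, and at least one of $x,x'$ lies in $D$.
- (A3) There is $K_0$ such that for all $L$ and $z\notin D$, some $z'\in L^{-1}\mathbb Z^2\setminus D$ satisfies $|z-z'|+|g(z)-g(z')|\le K_0/L$.

**Remark 1.** The dynamics depends only on $g|_{D^c}$. Thus (A2) asks that the boundary data have some strictly increasing extension to $D$. Assumption (A3) holds if $g$ is Lipschitz on $D^c$, and it also allows jumps (see Section 5). Our variables are already diffusively rescaled. To obtain beads at spacing of order one, multiply heights by $L$ and times by $L^2$.

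For $p=(a,b)\in(0,\infty)^2$, define the surface tension
$$
\sigma(p)=-1-\log\Big(\frac{a+b}{\pi}\,\sin\frac{\pi a}{a+b}\Big),
$$
and put $\sigma=+\infty$ elsewhere. This function is known from the static theory [24, 15]. The argument of the logarithm is concave, positive and homogeneous of degree one. Hence $\sigma$ is convex and decreasing. Its Hessian is positive definite, and $\sigma(p)\ge-\log(a+b)$.

Let $\mathcal A$ be the set of increasing $h:\mathbb R^2\to\mathbb R$ with $h=g$ on $D^c$, regarded as a subset of $L^2(D)$. Increasing functions are differentiable almost everywhere [10]. We write $\nabla h$ for the pointwise gradient, which is the absolutely continuous part of the distributional gradient. Put
$$
\mathcal E(h)=\int_D\sigma(\nabla h)\,dx\quad\text{for }h\in\mathcal A,\qquad \mathcal E=+\infty\quad\text{on }L^2(D)\setminus\mathcal A .
$$
By Lemma 8, $\mathcal E$ is convex and lower semicontinuous, and the closure of its domain is $\mathcal A$. Therefore [6] the inclusion $\partial_th\in-\frac12\partial\mathcal E(h)$ defines a contraction semigroup $(S_t)$ on $\mathcal A$. Wherever the solution is smooth with gradient in $(0,\infty)^2$, it satisfies
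$$
\partial_th=\tfrac12\operatorname{div}\nabla\sigma(\nabla h).
$$

**Notation.** We write $\|\cdot\|$ for the norm of $L^2(D)$ and $|\cdot|_p$ for the $\ell^p$ norm. A configuration $y\in\mathcal P_L$ is identified with the step function $x\mapsto y_{\lfloor Lx\rfloor}$. Constants $c,C$ depend only on $D$ and $g$, and $L$ is taken sufficiently large.

## 3. Main results

Let $H$ be the length of an interval containing the frozen heights of all neighbors of $V$. For $\mathcal P_L$ we take $H=\sup g-\inf g$. Put
$$
\lambda=\frac{\pi^2}{2H^2},\qquad q(t)=1\wedge\frac4\pi e^{-\lambda t}.
$$

**Theorem 2.** *Assume (A1)–(A3). For all $y\in\mathcal P_L$, $h\in\mathcal A$ and $t\ge0$,*
$$
\mathbb E\|Y(t;y)-S_th\|\le\sqrt{q(t)}\,\|y-h\|+CL^{-1/300}.
$$
*Moreover, $\mathcal E$ has a unique minimizer $h_\infty$, and $\|S_th-h_\infty\|\le\sqrt{q(t)}\,\|h-h_\infty\|$.*

Let $d_y(t)$ be the total variation distance between the law of $Y(t;y)$ and $\pi$, and let
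$$
t_{\rm mix}(\varepsilon)=\sup_y\inf\{t:d_y(t)\le\varepsilon\}.
$$
The next theorem holds for every $\mathcal P$, without (A1)–(A3).

**Theorem 3.** *For all $y,y'\in\mathcal P$, $1\le p<\infty$ and $t\ge0$,*
$$
\mathbb E|Y(t;y')-Y(t;y)|_p^p\le q(t)\,|y'-y|_p^p. \tag{2}
$$
*The spectral gap is at least $\lambda$. For $\varepsilon\in(0,1/2)$,*
$$
t_{\rm mix}(\varepsilon)\le H^2+\lambda^{-1}\log\frac n{\varepsilon^2},\qquad
t_{\rm mix}(\varepsilon)-t_{\rm mix}(1-\varepsilon)\le H^2+\lambda^{-1}\log\frac2{\varepsilon^3}.
$$

**Theorem 4.** *Assume (A1)–(A3). For every $\varepsilon\in(0,1)$ and all sufficiently large $L$,*
$$
c\log L\le t_{\rm mix}(\varepsilon)\le C\log L.
$$
*Consequently $t_{\rm mix}(\varepsilon)/t_{\rm mix}(1-\varepsilon)\to1$. In microscopic units, the mixing time is of order $L^2\log L$ and the cutoff window is $O(L^2)$.*

**Remark 5.** The exponent $1/300$ is not optimized. We do not identify the constant in the cutoff time, and we do not treat the dynamics in infinite volume.

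## 4. Outline of approach

(i) For reflected Brownian motions in an orthant, [4, 3] bound the $\ell^1$ distance under synchronous coupling by the survival probability of an absorbed Markov chain. In Section 6 we prove a bound of this form, in which the absorbed process is a single Brownian motion in an interval of length $H$. This is possible because colliding beads have the same height. Our test function is related to Wilson's sine weight [26], but is a function of the heights rather than of the sites.

(ii) In Section 7 we use an explicit eigenfunction for interlacing on a circle to estimate the volume of nearly planar configurations.

(iii) In Section 8 we compare microscopic entropy with $\mathcal E$. The errors are uniform over all profiles.

(iv) In Section 9 we compare the evolution variational inequalities of the two flows. This is a quantitative form of the stability method of [1]. The contraction from (i) supplies both concentration and uniformity in time.

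(v) In Section 10 we show that $h_\infty$ is $C^2$ in some disc. A barrier in that disc gives a solution which relaxes no faster than exponentially. The polynomial rate in Theorem 2 turns this into the lower bound of Theorem 4.

## 5. Examples

### 5.1. Planar boundary conditions

Let $D$ be any bounded Lipschitz domain. Let $g(x)=p\cdot x$ with $p\in(0,\infty)^2$, truncated far from $D$. Then (A1)–(A3) hold.

### 5.2. Gelfand–Tsetlin polytopes

Let $\gamma:[0,1]\to\mathbb R$ be increasing and bi-Lipschitz, and let $D=\{0<x_2<x_1<1\}$. Put $g(x)=\gamma((x_1+x_2)/2)$ on $(0,1)^2$, $g=\gamma(0)-1$ on $\{x_1\wedge x_2\le0\}$, and $g=\gamma(1)+1$ elsewhere. The assumptions hold, and $\mathcal P_L$ is the Gelfand–Tsetlin polytope with top row $(\gamma(k/L))_{0<k<L}$.

### 5.3. Young tableaux

Let $D=(0,1)^2$. Put $g(x)=(1+x_1+x_2)/4$ on $D$, $g=0$ on $\{x_1\wedge x_2\le0\}$, and $g=1$ elsewhere. The assumptions hold. Under $\pi$, the ranks of the beads form a uniform standard Young tableau of square shape. The function $\sum_v\cos(\pi y_v)$ satisfies the Neumann condition on every face and has eigenvalue $\pi^2/2$. Thus the rate $\lambda$ in Theorem 3 is attained for every $L$.

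## 6. Contraction of the synchronous coupling

*Proof of (2).* Translate the heights so that all beads in $V$ stay in $[0,H]$. Write $Y,Y'$ for the two solutions and $w=Y'-Y$, which vanishes outside $V$. For $s\ge0$,
$$
d\sum_v(w_v-s)_+^2=2\sum_{e=(u,v)}\big[(w_v-s)_+-(w_u-s)_+\big]\,(d\ell'_e-d\ell_e).
$$
When $\ell'_e$ grows we have $w_v\le w_u$, and when $\ell_e$ grows we have $w_v\ge w_u$. So the right side is nonpositive. In particular,
$$
y'\le y+s\quad\Longrightarrow\quad Y(t;y')\le Y(t;y)+s\ \text{ for all }t. \tag{3}
$$

Suppose now that $y\le y'$, so that $w\ge0$. Fix $t$. For $r\le t$, let $\Phi(r,\cdot)$ be the Neumann heat evolution on $[0,H]$, for time $t-r$, of the identity function. Then $\partial_r\Phi+\frac12\Phi''=0$ and $\Phi(t,x)=x$. The derivative $\Phi'(r,x)$ is the probability that a Brownian motion from $x$ stays in $(0,H)$ for time $t-r$. This probability is largest at $x=H/2$, where its sine series alternates. Hence
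$$
0\le\Phi'(r,x)\le q(t-r).
$$

Let $R_v,R'_v$ be the reflection terms in (1). By Itô's formula, $M(r)=\sum_v[\Phi(r,Y'_v)-\Phi(r,Y_v)]$ is a martingale plus the integral of
$$
\sum_v\big[\Phi'(r,Y'_v)\,dR'_v-\Phi'(r,Y_v)\,dR_v\big]. \tag{4}
$$
Let $U=\{v:w_v>0\}$. The function $w_v$ is continuous and of bounded variation, so $dw_v=dR'_v-dR_v$ does not charge $\{w_v=0\}$. The sites outside $U$ therefore contribute nothing to (4). Collisions between two sites of $U$ cancel, because the colliding beads have the same height.

It remains to consider edges between $v\in U$ and $u\notin U$. In $Y'$, the bead $u$ cannot push $v$ upward, since this would give $Y'_v=Y'_u=Y_u\le Y_v$. In $Y$, it cannot push $v$ downward, since this would give $Y_v=Y_u=Y'_u\ge Y'_v$. As $\Phi'\ge0$, the measure (4) is nonpositive. Therefore
$$
\mathbb E|w(t)|_1=\mathbb EM(t)\le M(0)\le q(t)|y'-y|_1.
$$

For general $y,y'$ and $s\ge0$, the configuration $z=y\vee(y'-s)$ belongs to $\mathcal P$. By (3), $(w_v(t)-s)_+\le Y_v(t;z)-Y_v(t;y)$. The ordered case gives
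$$
\mathbb E\sum_v(w_v(t)-s)_+\le q(t)\sum_v(y'_v-y_v-s)_+.
$$
Add the same inequality with $y$ and $y'$ exchanged. Taking $s=0$ proves (2) for $p=1$. Integrating against $p(p-1)s^{p-2}\,ds$ proves it for $p>1$. ∎

Let $P_t$ be the transition semigroup, and let $\operatorname{Lip}$ denote the Euclidean Lipschitz constant.

**Lemma 6.** *If $f$ is Lipschitz, its variance is at most $H^2\operatorname{Lip}(f)^2$, both under the law of $Y(t;y)$ and under $\pi$. For every Borel set $A$ and $s\ge0$,*
$$
\operatorname{Lip}(P_{H^2+s}1_A)\le\frac{\sqrt{q(s)}}{2H}. \tag{5}
$$

*Proof.* By (2), $\operatorname{Lip}(P_sf)\le\sqrt{q(s)}\operatorname{Lip}(f)$. The martingale $P_{t-r}f(Y(r))$ has quadratic variation
$$
\int_0^t|\nabla P_{t-r}f(Y(r))|_2^2\,dr\le\operatorname{Lip}(f)^2\int_0^\infty q(s)\,ds\le H^2\operatorname{Lip}(f)^2.
$$
This proves the variance bound at time $t$. The bound under $\pi$ follows by letting $t\to\infty$.

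For (5), take two synchronously coupled solutions and give one of them a drift of size $|y-y'|_2/H^2$, directed toward the other, until they meet. Reflection does not increase their distance, so they meet by time $H^2$. By Girsanov's theorem, the drift costs relative entropy at most $|y-y'|_2^2/(2H^2)$. Pinsker's inequality gives $\operatorname{Lip}(P_{H^2}1_A)\le1/(2H)$. Now apply $P_s$. ∎

*Completion of the proof of Theorem 3.* Neumann eigenfunctions are bounded, and hence Lipschitz by (5). By (2) with $p=1$, $P_t$ multiplies $\ell^1$ Lipschitz constants by at most $q(t)$. So every nonzero eigenvalue is at least $\lambda$.

The diameter of $\mathcal P$ is at most $H\sqrt n$. Thus (5) gives $d_y(H^2+s)\le\frac12\sqrt{nq(s)}$, which proves the first mixing bound.

For the window we combine overlap with concentration, as in [20]. Suppose $d_y(t)\le1-\varepsilon$, and let $\mu$ be the law of $Y(t;y)$. Put $f=P_{H^2+s}1_A$. The measure $\mu\wedge\pi$ has mass at least $\varepsilon$, so
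$$
\varepsilon\,|\mu(f)-\pi(f)|^2\le2\operatorname{Var}_\mu f+2\operatorname{Var}_\pi f\le q(s).
$$
Hence $d_y(t+H^2+s)\le\varepsilon$ as soon as $q(s)\le\varepsilon^3$. ∎

## 7. Volumes of nearly planar configurations

Write $[j,k]=je_1+k\mathbf 1$. The edges from $[j,k]$ lead to $[j+1,k]$ and $[j-1,k+1]$. For an even integer $N$, define a cell, its closure and its interior by
$$
Q=\{[j,k]:0\le j,k<N\},\quad \overline Q=\{[j,k]:0\le j,k\le N\},\quad Q^\circ=\{[j,k]:0<j,k<N\}.
$$
For $f$ increasing on $\overline Q$, let $Z(f)$ be the volume in $\mathbb R^{Q^\circ}$ of the increasing functions on $\overline Q$ that equal $f$ outside $Q^\circ$. By the Brunn–Minkowski inequality, $\log Z$ is concave. By translation, $Z(f+f')\ge Z(f)$ whenever $f'$ is increasing. We write $Z(p)$ when $f(v)=p\cdot v$. In this section all constants are universal.

**Lemma 7.** *Let $p=(a,b)\in(0,\infty)^2$ and $r=a+b$, and let $N$ be sufficiently large.*

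*(i) For $0<s\le1$,*
$$
\log Z(p)\le-N^2\sigma(p+s\mathbf 1)+CN\log(N/s).
$$

*(ii) Let $A(p)$ be the set of $\zeta\in\mathbb R^Q$ such that $|\zeta|_\infty\le3rN^{2/3}$ and $v\mapsto p\cdot v+\zeta_v$ is increasing. Then*
$$
\log\operatorname{vol}A(p)\ge-N^2\sigma(p)-CN^{5/3}\frac r{a\wedge b}.
$$

*Proof.* We use interlacing on a circle, for which compare [18]. Consider vectors $x$ with $x_0<\dots<x_{N-1}<x_N:=x_0+Nr$. Write $x\prec x'$ if $x_k<x'_k<x_{k+1}$ for all $k$, and let $\bar x$ be the mean of $x_0,\dots,x_{N-1}$. Put
$$
\Delta(x)=\prod_{0\le k<l<N}2\sin\frac{\pi(x_l-x_k)}{Nr},\qquad \omega_m=\frac{\pi(2m-N+1)}{Nr}\quad(0\le m<N).
$$
Up to a constant of modulus one, $\Delta(x)=\det[e^{i\omega_mx_k}]$. Hadamard's inequality gives $\Delta\le N^{N/2}$. We claim that for real $\alpha$,
$$
\int_{x\prec x'}e^{-\alpha N(\bar x'-\bar x)}\Delta(x')\,dx'=\Lambda(\alpha)\Delta(x),\qquad
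\Lambda(\alpha)=\frac{1+e^{-\alpha Nr}}{\prod_m|\alpha-i\omega_m|}. \tag{6}
$$
To see this, let $c_k$ be the column $(e^{(i\omega_m-\alpha)x_k})_m$. Integrating the determinant column by column gives $\det[c_{k+1}-c_k]$ divided by $\prod_m(i\omega_m-\alpha)$. Since $N$ is even, $c_N=-e^{-\alpha Nr}c_0$. Only two terms survive in the multilinear expansion, and their sum is $(1+e^{-\alpha Nr})\det[c_k]$. This proves (6).

Write $\alpha=(\pi/r)\cot\theta$ with $\theta\in(0,\pi)$. Comparing the sum of $\log|\alpha-i\omega_m|$ with its integral gives, uniformly in $\alpha$ and $r$,
$$
|\log\Lambda(\alpha)-NF(\alpha)|\le C\log N, \tag{7}
$$
where
$$
F(\alpha)=(-\alpha r)_+-\frac r{2\pi}\int_0^{\pi/r}\log(\alpha^2+\omega^2)\,d\omega=1+\log\frac{r\sin\theta}\pi-\theta\cot\theta.
$$
Differentiation gives $F'=-r\theta/\pi$ and $0<F''\le r^2/\pi^2$. We choose $\theta=\pi a/r$. Then
$$
F'(\alpha)=-a,\qquad F(\alpha)+\alpha a=-\sigma(p),\qquad|\alpha|\le1/(a\wedge b). \tag{8}
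$$

(i) Apply (6)–(8) with $p'=(a',b')=p+s\mathbf 1$ in place of $p$. Take a configuration counted by $Z(p)$ and add $s\mathbf 1\cdot v$ to it. Then perturb each of the $2N-1$ values at $[j,0]$, $1\le j\le N$, and $[N,k]$, $1\le k<N$, by at most $s/4$. Give $[j,N]$ the same perturbation as $[j,0]$.

The result is increasing, so its lines satisfy $x^0\prec\dots\prec x^N$, up to a null set. The line $x^0$ is equally spaced. A factor of $\Delta(x^N)$ whose indices are at cyclic distance $l$ is at least $1-1/(4l)$ times the corresponding factor of $\Delta(x^0)$. Hence $\Delta(x^N)\ge N^{-CN}\Delta(x^0)$. Iterating (6),
$$
\Lambda(\alpha)^N\ge Z(p)\,(s/2)^{2N-1}\,e^{-\alpha N^2a'-|\alpha|Ns/4}\,N^{-CN}.
$$
Since $|\alpha|\le1/s$, the claim follows from (7) and (8).

(ii) By (6),
$$
\Lambda(\alpha)^{-1}e^{-\alpha N(\bar x'-\bar x)}\frac{\Delta(x')}{\Delta(x)}\,1_{x\prec x'}
$$
is a transition density. Reflecting (6) shows that $\Delta^2\,dx$ is invariant for it. Start the chain $x^0,\dots,x^{N-1}$ from the density $(Nr)^{-N}\Delta^2$ on $\{|\bar x-(N-1)r/2|\le r/2\}$. This set is a fundamental domain for unordered configurations on a circle of length $Nr$. Thus every line, modulo $Nr$, has the law of the circular unitary ensemble.

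In that ensemble, the number of points in an arc is a sum of at most $N$ independent Bernoulli variables [14]. Apply Hoeffding's inequality to the arcs with endpoints in $r\mathbb Z$. With probability $1-o(1)$,
$$
|x^j_l-x^j_k-(l-k)r|\le rN^{2/3}\quad\text{for all }j,k,l.
$$
By (6)–(8), for real $z$,
$$
\mathbb Ee^{zN(\bar x^{j+1}-\bar x^j-a)}=e^{-zNa}\frac{\Lambda(\alpha-z)}{\Lambda(\alpha)}\le N^Ce^{Nz^2r^2}.
$$
So, with probability $1-o(1)$, also $|\bar x^{j+1}-\bar x^j-a|\le rN^{-1/3}$ for all $j$.

On these two events, $\zeta_{[j,k]}=x^j_k-ja-kr$ belongs to $A(p)$, and its density is
$$
\frac{\Delta(x^0)\Delta(x^{N-1})}{(Nr)^N\Lambda(\alpha)^{N-1}}\,e^{-\alpha N(\bar x^{N-1}-\bar x^0)}
\le r^{-N}\exp\big(N(N-1)\sigma(p)+|\alpha|rN^{5/3}+CN\log N\big).
$$
The volume of $A(p)$ is at least half the reciprocal of this bound. Finally use $-\log r\le\sigma(p)$ and (8). ∎

## 8. Entropy and surface energy

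Let $d(x)=\operatorname{dist}(x,D^c)$ and $D_\delta=\{d>2\delta\}$. Let $\eta_\delta$ be a standard even mollifier supported in the disc of radius $\delta$. For increasing $h$ with oscillation at most $H$, telescoping along diagonals gives
$$
\int_D\big(h(x+s\mathbf 1)-h(x-s\mathbf 1)\big)\,dx\le Cs,\qquad\int_D|\nabla h|_1\le C. \tag{9}
$$
The function $f=h*\eta_\delta$ is increasing, with $|\nabla f|\le C/\delta$ and $|\nabla^2f|\le C/\delta^2$.

**Lemma 8.** *The functional $\mathcal E$ is convex, lower semicontinuous and bounded below. It attains its minimum, and the closure of its domain is $\mathcal A$. For $h\in\mathcal A$ and $\delta<1/2$,*
$$
\int_{D_\delta}\sigma(\nabla(h*\eta_\delta))\le\mathcal E(h)+C\delta\log(1/\delta). \tag{10}
$$

*Proof.* Convexity is clear, and the lower bound follows from (9). The set $\mathcal A$ is precompact by (9). It is closed because a pointwise upper limit of its elements belongs to it. By (A2),
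$$
\mathcal E((1-\rho)h+\rho g)\le C\log(1/\rho)\qquad(h\in\mathcal A,\ 0<\rho<1/2), \tag{11}
$$
so the domain is dense in $\mathcal A$.

The singular part of the gradient of $h$ is nonnegative. Hence $\nabla(h*\eta_\delta)\ge(\nabla h)*\eta_\delta$. By Jensen's inequality, the left side of (10) is at most $\int_D\chi\,\sigma(\nabla h)$, where $\chi=1_{D_\delta}*\eta_\delta$. In $D$, the function $1-\chi$ vanishes outside a set of area $C\delta$. Since $\sigma(p)\ge\log\delta-\delta|p|_1$, we obtain (10).

As $\delta\to0$, we have $\nabla(h*\eta_\delta)\to\nabla h$ almost everywhere. The negative parts of the integrands in (10) are uniformly integrable by (9). Fatou's lemma shows that, on $\mathcal A$,
$$
\mathcal E(h)=\sup_\delta\Big[\int_{D_\delta}\sigma(\nabla(h*\eta_\delta))-C\delta\log(1/\delta)\Big].
$$
This is a supremum of lower semicontinuous functions. Compactness then gives a minimizer. ∎

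From now on, put
$$
\rho=L^{-1/72},\qquad\delta=\rho^3,\qquad\beta=\kappa\rho/2,\qquad N=2\lceil\sqrt L\,\rceil.
$$

The following construction restores the boundary condition after smoothing. Given $h\in\mathcal A$ and a smooth increasing $f$, let
$$
u=(1-\rho)\operatorname{median}(h-\beta d,\ f,\ h+\beta d)+\rho g. \tag{12}
$$
If $x\le x'$, the median decreases by at most $\beta|d(x')-d(x)|$ from $x$ to $x'$. By (A2), $u$ therefore has the following properties.

- (a) $u\in\mathcal A$, and $u$ satisfies (A2) with $\beta$ in place of $\kappa$.
- (b) $|u-h|\le|f-h|+H\rho$.
- (c) $u=(1-\rho)f+\rho g$ on the set $G=\{d\ge\rho,\ |f-h|\le\beta\rho\}$.

For a probability measure $\mu$ on $\mathcal P_L$, let $\mathcal H(\mu)$ be $-L^{-2}$ times the differential entropy of $(Ly_v)_{v\in V}$ under $\mu$.

**Lemma 9.** *For every $h\in\mathcal A$ there is a probability measure $\nu$ on $\mathcal P_L$, supported in $\{\|y-h\|\le C\rho\}$, such that*
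$$
\mathcal H(\nu)\le\mathcal E(h)+C\rho\log L.
$$

*Proof.* Let $f=h*\eta_\delta$ and define $u$ by (12). Tile $\mathbb Z^2$ by translates of $Q$. Call a cell *good* if the corresponding closed parallelogram, scaled by $1/L$, lies in $G$. If $x$ lies in a scaled cell, then $|f-h|\le h(x+2\delta\mathbf 1)-h(x-2\delta\mathbf 1)$ throughout that cell. By (9), the part of $D$ outside the good cells has area at most $C(\rho+\delta/\rho^2)\le C\rho$. Likewise, at most $C\rho L^2$ sites of $V$ lie outside good cells.

In each good cell choose a point $x_*$ and set $p=(1-\rho)\nabla f(x_*)+\frac\beta2\mathbf 1$. The gradient of $f$ varies by at most $CN/(\delta^2L)=o(\beta)$ in the cell. Hence $p\ge(1-\rho)\nabla f$ throughout the cell. Moreover, the increments of $Lu(v/L)$ along its edges in direction $e_i$ are at least $p_i+\beta$.

Let $\chi_v$ be the minimum of $1$ and $N^{-5/6}$ times the graph distance from $v$ to the complement of its cell. Consider the configurations
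$$
Ly_v=Lu(v/L)+\begin{cases}\chi_v\zeta_v&\text{in a good cell, where }\zeta\in A(p),\\ \xi_v&\text{at the other sites of }V,\text{ where }|\xi_v|\le\beta/4.\end{cases}
$$
We have $N^{-5/6}|\zeta|_\infty\le C\delta^{-1}N^{-1/6}\le\beta/4$. Along an edge inside a good cell, the perturbation therefore decreases by at most $p_i+\beta/4$. Along any other edge, it is at most $\beta/4$ in absolute value at each endpoint. So all these configurations lie in $\mathcal P_L$. By (b) and (9), they are within $C\rho$ of $h$.

Let $\nu$ be uniform on this set. In each good cell, $\sum_v\log(1/\chi_v)\le CN^{11/6}$. Lemma 7(ii) gives
$$
\mathcal H(\nu)\le\int_{\text{good cells}}\sigma(\nabla f)+C\Big(\frac{N^{-1/3}}{\delta\rho}+N^{-1/6}+\rho\log L\Big).
$$
Since $\sigma(\nabla f)\ge-C\log L$, we can extend the integral to $D_\delta$ at a cost of $C\rho\log L$. Now apply (10). ∎

We also need to pass from a configuration $y\in\mathcal P_L$ to an element of $\mathcal A$. Put
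$$
g^-(x)=\sup_{z\notin D,\ z\le x}g(z),\qquad g^+(x)=\inf_{z\notin D,\ z\ge x}g(z),\qquad\hat y=(y\vee g^-)\wedge g^+\in\mathcal A.
$$
By (A3),
$$
g^-(x-C\mathbf 1/L)-C/L\le y(x)\le g^+(x+C\mathbf 1/L)+C/L.
$$
Applying (9) to $g^\pm$, we get
$$
\|\hat y-y\|_{L^1(D)}\le C/L. \tag{13}
$$

**Lemma 10.** *Let $\mu$ be a probability measure on $\mathcal P_L$ with mean $m$. There is $u\in\mathcal A$ of finite energy such that*
$$
\|u-m\|\le C\rho,\qquad\mathcal E(u)\le\mathcal H(\mu)+C\rho\log L.
$$

*Proof.* Let $f=m*\eta_\delta$, and define $u$ by (12) with $h=\hat m$. It has finite energy by (a). By (9) and (13), $\|f-\hat m\|_{L^1(D)}\le C\delta$. Hence $\|u-m\|\le C\rho$ and $|D\setminus G|\le C\rho$. For the energy bound we may assume $\mathcal H(\mu)<\infty$.

Fix a tiling by translates of $Q$, and consider the cells whose closure lies in $V$. At most $C(L^2/N+NL)$ sites of $V$ lie outside their interiors. Each such site has entropy at most $C\log L$. By concavity of $\log Z$, the conditional entropy of the interior of the cell $v+Q$, given its boundary, is at most $\log Z(Lm_{v+\cdot})$. Put
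$$
z(x)=N^{-2}\log Z(Lm_{\lfloor Lx\rfloor+\cdot})\le C\log L.
$$
Use subadditivity of entropy, and average over the $N^2$ translates of the tiling. Bounding $z$ by $C\log L$ in a boundary layer of area $C\delta$, we obtain
$$
-\mathcal H(\mu)\le\int(1_{D_\delta}*\eta_\delta)\,z+C\rho\log L=\int_{D_\delta}z*\eta_\delta+C\rho\log L.
$$

By concavity again, $(z*\eta_\delta)(x)\le N^{-2}\log Z(Lf(x+\cdot/L))$. The increments of $Lf(x+\cdot/L)$ on $\overline Q$ are at most those of the plane with slope $\nabla f(x)+\frac\beta2\mathbf 1$. Monotonicity of $Z$ and Lemma 7(i), with $s=\beta/2$, now give
$$
\mathcal H(\mu)\ge\int_{D_\delta}\sigma(\nabla f+\beta\mathbf 1)-C\rho\log L.
$$

Almost everywhere on $G$, we have $\nabla u\ge(1-\rho)(\nabla f+\beta\mathbf 1)$ by (c). There $\sigma(\nabla u)\le\sigma(\nabla f+\beta\mathbf 1)+2\rho$. On $D\setminus G$, we have $\sigma(\nabla u)\le C\log L$ and $\sigma(\nabla f+\beta\mathbf 1)\ge-C\log L$. The lemma follows. ∎

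## 9. Proof of the hydrodynamic limit

Let $\mu_t$ be the law of $Y(t;y)$, and let $m(t)$ be its mean. The Neumann heat flow in a convex domain is the gradient flow of the entropy for the Euclidean Wasserstein distance $W_2$ [1]. Since the entropy $\mathcal H(\mu_t)$ decreases, the corresponding variational inequality gives, in our normalization,
$$
L^{-2}W_2^2(\mu_{t+\tau},\nu)-L^{-2}W_2^2(\mu_t,\nu)\le\tau\big(\mathcal H(\nu)-\mathcal H(\mu_{t+\tau})\big) \tag{14}
$$
for every probability measure $\nu$ on $\mathcal P_L$. Likewise [6], for $h,u\in\mathcal A$,
$$
\|S_\tau h-u\|^2-\|h-u\|^2\le\tau\big(\mathcal E(u)-\mathcal E(S_\tau h)\big). \tag{15}
$$

*Proof of Theorem 2.* We first show that $\mu_t$ is concentrated. The height $Y_v$ is at most the average of $Y$ over the square $v+[0,N)^2$. By Lemma 6, this average has standard deviation at most $H/N$. Hence
$$
\mathbb E|Y_v-m_v|=2\,\mathbb E(Y_v-m_v)_+\le2H/N+2(m_{v+N\mathbf 1}-m_v).
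$$
Summing along diagonals, and using that the heights are bounded, we get
$$
\mathbb E\|Y(t;y)-m(t)\|^2\le CL^{-1/2}\qquad\text{for all }t. \tag{16}
$$

Let $0<t\le T:=\lambda^{-1}\log L$. Put $J=\lceil t/\sqrt\rho\,\rceil$ and $\tau=t/J$, and define
$$
m_k=m(k\tau),\qquad h_k=S_{k\tau}\big((1-\rho)\hat y+\rho g\big).
$$
Let $\nu_k$ be given by Lemma 9 for $h_k$. Let $u_{k+1}$ be given by Lemma 10 for $\mu_{(k+1)\tau}$. By (16), for every $s$,
$$
L^{-2}W_2^2(\mu_s,\nu_k)=\|m(s)-h_k\|^2+O(\rho).
$$
So (14) gives
$$
\|m_{k+1}-h_k\|^2\le\|m_k-h_k\|^2+\tau\big(\mathcal E(h_k)-\mathcal E(u_{k+1})\big)+C\rho\log L.
$$
Inequality (15), with $u=u_{k+1}$, gives
$$
\|m_{k+1}-h_{k+1}\|^2\le\|m_{k+1}-h_k\|^2+\tau\big(\mathcal E(u_{k+1})-\mathcal E(h_{k+1})\big)+C\rho.
$$
Add these inequalities and sum over $k<J$. The energies telescope. By (11), (13) and the lower bound on $\mathcal E$,
$$
\|m_J-h_J\|^2\le C\rho^2+C\tau\log L+CJ\rho\log L\le C\sqrt\rho\,\log^2L.
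$$
Together with (16) and the contractivity of $S_t$, this shows that
$$
\mathbb E\|Y(t;y)-S_t\hat y\|\le CL^{-1/300}\qquad(y\in\mathcal P_L,\ t\le T). \tag{17}
$$

Now take $h,h'\in\mathcal A$. Apply (17) and (2) to the configurations $h(v/L)$ and $h'(v/L)$, and let $L\to\infty$ with $t$ fixed. This yields
$$
\|S_th-S_th'\|^2\le q(t)\|h-h'\|^2. \tag{18}
$$
Minimizers of $\mathcal E$ are fixed by $S_t$, so the assertions about $h_\infty$ follow.

For $t>T$, apply (17) conditionally on $Y(t-T;y)$. By (18), both $S_T\hat Y(t-T;y)$ and $S_t\hat y$ lie within $CL^{-1/2}$ of $h_\infty$. Thus (17) holds for all $t$. The theorem follows from (13), (17) and (18). ∎

## 10. The limit shape and cutoff

We first record a comparison inequality that allows for singular gradients.

**Lemma 11.** *Let $h,\tilde h$ be increasing functions that agree outside a compact subset of an open set $U$. Suppose that on $U$ either $\tilde h=h\vee\varphi$ or $\tilde h=h\wedge\varphi$, with $\varphi$ Lipschitz. Suppose also that $\nabla\varphi=\mathbf p$ almost everywhere on $\{\tilde h\ne h\}$, where $\mathbf p\in C^1(U;(0,\infty)^2)$. Then*
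$$
\int_{\{\tilde h\ne h\}}\big(\sigma(\nabla\tilde h)-\sigma(\nabla h)\big)\le-\int_U(\tilde h-h)\operatorname{div}\nabla\sigma(\mathbf p).
$$

*Proof.* By convexity, the left side is at most $\int_U\nabla\sigma(\mathbf p)\cdot\nabla(\tilde h-h)$. The increments of $\tilde h$ exceed those of $h$ by at most a Lipschitz term. So the singular part of the distributional gradient of $\tilde h-h$ is nonpositive. Since $\nabla\sigma\le0$, including this singular part increases the integral. Now integrate by parts. ∎

We use the following case of Savin's small perturbation theorem [22]. For its use in random surface problems, compare [11]. Let $A(\xi)$ be a smooth field of positive semidefinite matrices, with $A(0)$ positive definite. For every small $\delta_0>0$ there are $c_0>0$ and $\gamma\in(0,1)$ with the following property. If $w$ is a continuous viscosity solution of
$$
\operatorname{tr}\big(A(\nabla w)\nabla^2w\big)=0 \tag{19}
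$$
in the unit disc and $|w|\le c_0$, then the $C^{2,\gamma}$ norm of $w$ on the concentric disc of radius $1/2$ is at most $\delta_0$.

**Lemma 12.** *There is a disc in $D$ on which $h_\infty$ is $C^2$, has gradient in $(0,\infty)^2$, and satisfies $\operatorname{div}\nabla\sigma(\nabla h_\infty)=0$.*

*Proof.* Since $\mathcal E(h_\infty)<\infty$, there is a point $x_0\in D$ at which $h_\infty$ is differentiable with gradient $p\in(0,\infty)^2$. Let $A(\xi)$ be $\nabla^2\sigma(p+\xi)$ multiplied by a smooth nonnegative cutoff that equals one near $0$ and is supported where $p+\xi\in(0,\infty)^2$. Take $\delta_0$ so small that the cutoff equals one on $\{|\xi|\le\delta_0\}$. Choose $r$ so that the closed disc of radius $2r$ about $x_0$ lies in $D$, and so that $h_\infty$ is within $c_0r/2$ of its tangent plane on that disc.

Let $B$ be the open disc of radius $r$ about $x_0$. For small $\tau>0$, put
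$$
g_\tau(x)=(h_\infty*\eta_\tau)(x)+\tau\arctan(x_1+x_2).
$$
The pair $(B,g_\tau)$ satisfies (A1)–(A3). By Theorem 2, its energy has a unique minimizer $u$.

*Comparison.* Suppose that an increasing function $f$ has finite energy on a bounded open set $U$, and minimizes that energy given its values outside $U$. We claim that if $\{f>u\}\subset B\cap U$, then $f\le u$ almost everywhere. Indeed, $f\wedge u$ is a competitor for $f$, so
$$
\int_{\{f>u\}}\sigma(\nabla f)\le\int_{\{f>u\}}\sigma(\nabla u).
$$
Thus $u\vee f$ is a minimizer for $(B,g_\tau)$, and uniqueness proves the claim. The same holds with the inequalities reversed. Applying this to translates of $h_\infty$, we get, almost everywhere,
$$
h_\infty(x-\tau\mathbf 1)-2\tau\le u(x)\le h_\infty(x+\tau\mathbf 1)+2\tau. \tag{20}
$$

*Continuity.* Fix $z\in\partial B$, with inward unit normal $\mathbf n$. We show that $\limsup_{x\to z}u(x)\le g_\tau(z)$. If some coordinate $\mathbf n_i$ is nonpositive, then the ray from $x\in B$ in direction $e_i$ leaves $B$ at a point that tends to $z$ as $x\to z$. Monotonicity gives the claim in this case.

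Otherwise $\mathbf n\in(0,\infty)^2$. Since $|x-z|^2\le2r\,\mathbf n\cdot(x-z)$ on $\overline B$, the plane
$$
l(x)=g_\tau(z)+(\nabla g_\tau(z)+K\mathbf n)\cdot(x-z)
$$
lies above $g_\tau$ on $\overline B$ when $K$ is large. By Lemma 11 with $\mathbf p=\nabla l$, the competitor $u\wedge(l\vee g_\tau)$ has no more energy than $u$. Hence $u\le l$ almost everywhere in $B$, and so everywhere in $B$ by monotonicity. This again gives the claim. The lower limit is treated symmetrically.

By compactness, there is a function $\omega$ with $\omega(0+)=0$ such that $|u(x+z)-u(x)|\le\omega(|z|)$ whenever $x\notin B$ or $x+z\notin B$. The comparison principle, applied to $f=u(\cdot+z)-\omega(|z|)$, extends this bound to almost every $x$. Since $u$ is increasing, it is continuous.

*Regularity.* Suppose a $C^2$ function $\varphi$ touches $u$ strictly from below at a point of $B$ where $\nabla\varphi\in(0,\infty)^2$ and $\operatorname{div}\nabla\sigma(\nabla\varphi)>0$. Replace $u$ near this point by $u\vee(\varphi+s)$, for small $s>0$. The result is increasing, and it has strictly smaller energy by Lemma 11. This is impossible. The same argument applies to functions touching from above.

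Subtract the tangent plane from $u$, and rescale both space and height by $1/r$. The resulting function is a viscosity solution of (19). By (20), it is bounded by $c_0$ when $\tau$ is small. Savin's theorem gives a $C^{2,\gamma}$ bound that is uniform in $\tau$. By (20), $u\to h_\infty$ almost everywhere in $B$ as $\tau\to0$. The lemma follows. ∎

*Proof of Theorem 4.* By Theorem 3, only the lower bound remains. Choose a closed disc, with center $x_0$ and radius $r$, inside the disc of Lemma 12. Put
$$
s(x)=\big(1-|x-x_0|^2/r^2\big)_+,\qquad\psi=s^3.
$$
There is $a_0>0$ such that $h_\infty+a\psi\in\mathcal A$ for $0\le a\le a_0$, with gradient in a fixed compact subset of $(0,\infty)^2$ near this disc. Using the equation for $h_\infty$, we obtain there, for a large constant $K$,
$$
\tfrac12\operatorname{div}\nabla\sigma(\nabla h_\infty+a\nabla\psi)\ge a\big(c\,s\,|x-x_0|^2-Cs^2\big)\ge-Ka\psi. \tag{21}
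$$

Let $\varphi(t)=h_\infty+a_0e^{-Kt}\psi$ and $h(t)=S_t\varphi(0)$. We claim that $h(t)\ge\varphi(t)$. For almost every $t$ and every $f\in\mathcal A$, the inclusion $-2\dot h\in\partial\mathcal E(h)$ gives
$$
2\langle\dot h,(f-h)_+\rangle\ge\mathcal E(h)-\mathcal E(h\vee f). \tag{22}
$$
For $f=h_\infty$, the right side equals $\mathcal E(h\wedge h_\infty)-\mathcal E(h_\infty)\ge0$. So $\|(h_\infty-h)_+\|$ is nonincreasing, and $h(t)\ge h_\infty$. In particular, $(\varphi-h)_+$ is supported in the chosen disc.

Now take $f=\varphi$ in (22). By Lemma 11 and (21),
$$
\langle\dot h,(\varphi-h)_+\rangle\ge\langle\dot\varphi,(\varphi-h)_+\rangle.
$$
Thus $\|(\varphi-h)_+\|$ is nonincreasing, which proves the claim. Consequently,
$$
\|h(t)-h_\infty\|\ge ce^{-Kt}.
$$

Start the process from $y_v=\varphi(0,v/L)$, and take $t=\log L/(600K)$. Then $\|h(t)-h_\infty\|\ge cL^{-1/600}$. Theorem 2, applied at time $t$ and in the limit of large times, gives
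$$
\mathbb E\|Y(t;y)-h(t)\|\le CL^{-1/300},\qquad\int\|y'-h_\infty\|\,\pi(dy')\le CL^{-1/300}.
$$
By Markov's inequality, the set $\{y':\|y'-h_\infty\|\le L^{-1/400}\}$ has probability tending to $1$ under $\pi$ and to $0$ under $\mu_t$. Hence $d_y(t)\to1$, and $t_{\rm mix}(\varepsilon)\ge\log L/(600K)$ for large $L$. ∎
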